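\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{problem}{Problem}

\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\CC}{{\mathbb{C}}}
\newcommand{\QQ}{{\mathbb{Q}}}
\newcommand{\ZZ}{{\mathbb{Z}}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Jac}{{\rm Jac}}
\newcommand{\modal}{{\rm mod}}

\begin{document}
\title[Aspherical discriminant complements]{Aspherical discriminant complements and the geometric genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

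\begin{abstract}
The complement of the discriminant in the versal unfolding of a simple singularity is aspherical. The same is expected for the cusp singularities and for the singularities of Arnold's strange duality. We determine how far this property can extend. If the general member of a $\mu$-constant stratum of surface singularities in $\CC^3$ has an aspherical discriminant complement, then it is rational or minimally elliptic. In any number of variables, such a singularity has corank at most four and its modality is bounded by an absolute constant. Both results come from an obstruction which is inherited under adjacency and is carried by five invertible polynomials.
\end{abstract}
\maketitle

\section*{Introduction}
In mirror symmetry, the base of the versal unfolding of a singularity plays the role of the K\"ahler moduli space of its mirror partner. Ebeling and Takahashi \cite{ET} derive from an invertible polynomial in three variables a mirror pair consisting of an orbifold curve and a cusp singularity with a group action. Their construction contains Arnold's strange duality and continues it to singularities of arbitrary modality and to curves of arbitrary genus.

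For the cusp singularities and the fourteen exceptional unimodal singularities, the geometry of the base is well understood. By Looijenga \cite{Lo1,Lo2}, the complement of the discriminant is described by a hyperplane arrangement in a contractible domain. One would like to know how much of this picture survives for the other singularities. Its most basic expected consequence is the subject of a question which goes back to Arnold, Brieskorn, Pham, and Thom (cf.\ \cite{Br,Al}).

\begin{problem}
For which isolated hypersurface singularities $f$ is the complement $X_f$ of the discriminant in the versal unfolding aspherical, that is, a $K(\pi,1)$-space?
\end{problem}

For the simple singularities, asphericity is a theorem of Deligne \cite{De}. Allcock \cite{Al} derived it for all unimodal singularities from a curvature conjecture about finite Coxeter groups. A proof of the related conjecture for Artin groups is given in the preprint \cite{OA}. In the negative direction, Kn\"orrer \cite{Kn} found counterexamples among complete intersections, and non-aspherical strata of differentials and spaces of stability conditions are exhibited in \cite{CHQY}.

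The space $X_f$ can change along a $\mu$-constant stratum. We study it at the \emph{general} members of the stratum, which form an open dense subset (see Section~\ref{sect:disc}). Let $p_g$ denote the geometric genus.

\begin{theorem}\label{thm:surface}
Let $f(x,y,z)$ have an isolated critical point and be general in its $\mu$-constant stratum. If $X_f$ is aspherical, then $p_g\le 1$. In other words, the singularity is rational or minimally elliptic.
\end{theorem}

\begin{theorem}\label{thm:all}
There is a constant $m_0$ with the following property. Let $f$ have an isolated critical point, in any number of variables, and be general in its $\mu$-constant stratum. If $X_f$ is aspherical, then $f$ has corank at most $4$ and modality at most $m_0$.
\end{theorem}

Neither theorem assumes weighted homogeneity or non-degeneracy. Both are deduced from the following criterion. Adjacency is understood up to adding squares of new variables and is defined in Section~\ref{sect:adj}.

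\begin{theorem}\label{thm:five}
Let $f$ have Milnor number $\mu$ and modality $m$. Suppose that $f$ is adjacent to one of the invertible polynomials
\[
x^3+y^{10},\quad x^3y+y^8,\quad x^3+yz^2+y^7,\quad x^3+y^5+z^3,\quad x^3y+y^3z+z^3 .
\]
Then $\pi_1(X_f)$ contains a free abelian group of rank $\mu-m+1$. If $f$ is general in its $\mu$-constant stratum, then $X_f$ is not aspherical.
\end{theorem}

For general $f$, the space $X_f$ has the homotopy type of a complex of dimension $\mu-m$. So the obstruction is the one familiar from generic hyperplane arrangements \cite{Ha}: the fundamental group contains an abelian group whose rank is too large. We produce commuting loops by letting the critical values tend to zero at different rates. We show that the loops are independent by means of the twisted vanishing homology of Givental \cite{Gi}. This gives rank $\mu-m$ for every singularity.

The additional generator comes from a phenomenon discovered by Pham \cite{Ph} for $x^3+y^9$. A special member of a $\mu$-constant family may decompose into simple singularities in a way in which the general member does not. A Lefschetz theorem carries the resulting loops over to the general member. The dependence of $\pi_1(X_f)$ on the moduli has been studied by L\"onne \cite{Loe}.

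We do not obtain a complete solution of the Problem. We prove no new case of asphericity, we do not treat the special members of a stratum, and we do not compute $m_0$. Among the minimally elliptic singularities, Theorem~\ref{thm:five} excludes some but not all.

Section~\ref{sect:disc} introduces the discriminant complement and the twisted vanishing homology. The commuting loops are constructed in Section~\ref{sect:tori}. In Section~\ref{sect:adj} we show how abelian subgroups pass to adjacent singularities. Theorems~\ref{thm:five}, \ref{thm:surface}, and~\ref{thm:all} are proved in Sections~\ref{sect:five}, \ref{sect:surface}, and~\ref{sect:all} respectively. In Section~\ref{sect:ex} we return to orbifold curves and give examples.

\section{Discriminant complements and twisted vanishing homology}\label{sect:disc}
Let $\cO$ be the ring of germs of holomorphic functions at $0\in\CC^n$ and $\fm$ its maximal ideal. Let $f\in\fm^2$ have an isolated critical point. We write $J(f)$ for the Jacobian ideal, $\Jac(f)=\cO/J(f)$, and $\mu=\mu_f=\dim\Jac(f)$. We may assume that $f$ is a polynomial. Standard facts of singularity theory are taken from \cite{AGV}.

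Let $\cP$ be the space of polynomials of degree at most $N$, where $N$ is large. Choose a closed Milnor ball $\Omega$, a number $r>0$, and a small ball $B\subset\cP$ around $f$ such that the following holds for every $F\in B$. The fibers $F^{-1}(u)$ with $|u|\le r$ are transversal to $\partial\Omega$, and $F$ has $\mu$ critical points in $\Omega$, counted with multiplicities, with critical values $v_1,\dots,v_\mu$ of modulus less than $r$. Put
\[
D:=\{F\in B\,|\,v_1\cdots v_\mu=0\},\qquad M:=\{F\in B\,|\,v_1=\dots=v_\mu=0\},
\]
\[
X_f:=B\setminus D,\qquad \Gamma_f:=\pi_1(X_f).
\]
The germ of $(B,D)$ is the product of a smooth germ with the base and the discriminant of the miniversal unfolding. Hence $X_f$ has the homotopy type of the usual discriminant complement, which depends only on the stable right equivalence class of $f$.

A function in $M$ has a single critical point in $\Omega$, so $M$ is the $\mu$-constant stratum. Its codimension at $f$ is
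\[
\nu_f:=\dim\cP-\dim M=\mu_f-\modal(f),
\]
where $\modal(f)$ is the modality. For both facts see \cite{Ga}.

\begin{definition}
The germ $f$ is \emph{general} in its $\mu$-constant stratum if, near $f$, the set $M$ is smooth and is a stratum of a Whitney stratification of $(B,D)$.
\end{definition}

By the openness of versality, the general members form an open dense subset of each $\mu$-constant stratum.

\begin{proposition}\label{prop:bound}
If $f$ is general and $X_f$ is aspherical, then $\Gamma_f$ contains no free abelian group of rank $\nu_f+1$.
\end{proposition}

\begin{proof}
By the first isotopy lemma, $X_f$ is homotopy equivalent to the complement of $D$ in a small ball in a normal slice to $M$. This is a Stein manifold of dimension $\nu_f$. It therefore has the homotopy type of a CW complex of dimension at most $\nu_f$. If it is aspherical, then every subgroup of $\Gamma_f$ has cohomological dimension at most $\nu_f$.
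\end{proof}

We need a way to recognize non-trivial elements of $\Gamma_f$. Let $q$ be an indeterminate and $L$ the local system of rank one over $\QQ(q)$ on $\CC^\ast$ with monodromy $q$.

\begin{definition}
Let $\Omega'\subset\CC^n$ be a smoothly embedded closed ball and $F$ a function holomorphic near $\Omega'$. The set $K=\{x\in\Omega'\,|\,|F(x)|\le r'\}$ is a \emph{tube} for $F$ if the fibers $F^{-1}(u)$ with $|u|\le r'$ are smooth along $\partial\Omega'$ and transversal to it, and all critical values $u$ of $F|_K$ satisfy $0<|u|<r'$. For a tube we put
\[
V(K):=H_n\bigl(K\cap\{|F|\ge\rho\},\,K\cap\{|F|=\rho\};\,F^\ast L\bigr),
\]
where $\rho>0$ is smaller than the moduli of these critical values.
\end{definition}

The conditions on a tube are open. In a continuous family of tubes, the spaces $V(K)$ form a local system.

Suppose that $F|_K$ is a Morse function whose critical values have distinct arguments. Up to homotopy, $K\cap\{|F|\ge\rho\}$ is obtained from $K\cap\{|F|=\rho\}$ by attaching the Lefschetz thimbles over the radial segments which join the critical values to the inner circle. Each thimble, together with an orientation and a non-zero vector in the stalk of $L$ at its critical value, defines an element of $V(K)$. These elements form a basis, which we call a \emph{radial basis}.

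\begin{lemma}\label{lem:inj}
If $K'\subset K$ are tubes for the same function, then $V(K')\to V(K)$ is injective.
\end{lemma}

\begin{proof}
After a small perturbation of the function, a radial basis of $V(K')$ is mapped to a part of a radial basis of $V(K)$.
\end{proof}

The tubes $\Omega\cap\{|F|\le r\}$ define a local system $V$ of rank $\mu$ on $X_f$. For $r'\le r$, let $X_{r'}\subset X_f$ be the set of functions without critical values of modulus $r'$. On $X_{r'}$, the tubes $\Omega\cap\{|F|\le r'\}$ define a local subsystem $V_{r'}\subset V$.

\begin{lemma}\label{lem:wind}
Let $\gamma$ be a loop in $X_{r'}$. Let $w$ be the winding number along $\gamma$ of the product of the critical values of modulus less than $r'$. Then the monodromy of $V_{r'}$ along $\gamma$ has determinant $\pm q^{w}$. In particular, $w=0$ if $\gamma$ acts trivially on $V$.
\end{lemma}

\begin{proof}
We may assume that $\gamma$ consists of Morse functions with distinct critical values, and that their arguments are distinct except at finitely many moments. We transport a radial basis along $\gamma$. At an exceptional moment a thimble is changed only by thimbles with critical values of smaller modulus. This change of basis is unipotent. At the end of the loop the thimbles have been permuted, some orientations have been reversed, and the vectors in the stalks of $L$ have been multiplied by certain factors. The product of these factors is the monodromy of $\bigotimes_j L_{v_j}=L_{\prod v_j}$, which is $q^w$.
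\end{proof}

\section{Tori from chains of critical values}\label{sect:tori}
Let $\widetilde B$ be the space of functions $F\in B$ together with an ordering of their critical values. It is finite and flat over $B$, and $v_1,\dots,v_\mu$ are holomorphic functions on it. In this section, $(Z,0)$ is an irreducible analytic germ with a finite map to $\widetilde B$ which sends $0$ to the point over $f$.

\begin{definition}
A \emph{chain of length $k$} on $Z$ is a sequence of irreducible germs $Z=Z_0\supset Z_1\supset\dots\supset Z_k$ such that, for each $i\ge1$, one of the functions $v_j$ vanishes identically on $Z_i$ but not on $Z_{i-1}$.
\end{definition}

\begin{lemma}\label{lem:chain}
There is a chain on $Z$ of length at least $\dim Z-\dim M$.
\end{lemma}

\begin{proof}
As long as some $v_j$ does not vanish on $Z_{i-1}$, let $Z_i$ be an irreducible component of its zero set. Since $v_j(0)=0$, the dimension drops by exactly one. When the process stops, $Z_i$ is finite over a subset of $M$.
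\end{proof}

\begin{proposition}\label{prop:torus}
Suppose that $Z$ carries a chain of length $k$, and let $Z'\subset Z$ be a proper analytic subset. Then there are a smooth map from $T=(S^1)^k$ to $Z\setminus Z'$, with image arbitrarily close to $0$, and radii $0<r_0<\dots<r_l\le r$ with the following properties.
\begin{itemize}
\item[{\rm (i)}] On $T$, no $v_j$ has modulus $r_i$, and $|v_j|<r_0$ only if $v_j$ vanishes on $Z$.
\item[{\rm (ii)}] Let $w_i:\pi_1(T)\to\ZZ$ be the winding number of the product of the $v_j$ with $r_{i-1}<|v_j|<r_i$. Then $(w_1,\dots,w_l):\pi_1(T)\to\ZZ^l$ is injective.
\end{itemize}
\end{proposition}

\begin{proof}
Number the critical values so that $v_i$ vanishes on $Z_i$ but not on $Z_{i-1}$ for $i\le k$. For each integer $p\ge 2$ there is a point $z_p\in Z$ at distance less than $1/p$ from $0$ at which
\[
0<|v_k|<1/p,\qquad 0<|v_i|<|v_{i+1}|^p\quad (i=1,\dots,k-1).
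\]
Indeed, start with a suitable point of $Z_{k-1}$, move it slightly into $Z_{k-2}\setminus\{v_{k-1}=0\}$, and so on. No non-trivial linear combination of $\log|v_1|,\dots,\log|v_k|$ is bounded on the sequence $(z_p)$.

By resolution of singularities, there is a proper modification $\widehat Z\to Z$ with $\widehat Z$ smooth such that the preimage of $Z'$ and the zero sets of the non-zero $v_j$ lie in a normal crossing divisor, and such that all ideals $(v_i,v_j)$ are locally principal. A subsequence of lifts of the $z_p$ converges to a point of $\widehat Z$ over $0$. In adapted coordinates $s_1,\dots,s_e$ at this point, each non-zero $v_j$ is a unit times a monomial $s^{a_j}$ with $a_j\ne0$. The vectors $a_j$ are totally ordered by the componentwise order. By the choice of the $z_p$, the vectors $a_1,\dots,a_k$ are linearly independent.

Consider the torus $|s_1|=\dots=|s_e|=\delta$. Since the $a_j$ are totally ordered, distinct monomials $s^{a_j}$ have distinct degrees. So for small $\delta$ there are radii as in (i) such that each annulus contains exactly the $v_j$ belonging to one vector $a$. The corresponding winding number is a positive multiple of the linear form given by $a$. These linear forms span a space of dimension at least $k$. We take for $T$ a $k$-dimensional subtorus on whose fundamental group they have no common kernel.
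\end{proof}

\begin{corollary}\label{cor:rank}
If an irreducible component of $\widetilde B$ carries a chain of length $k$, then $\Gamma_f$ contains a free abelian group of rank $k$ which acts faithfully on $V$.
\end{corollary}

\begin{proof}
Take for $Z'$ the preimage of $D$. If a loop in $T$ acts trivially on $V$, then all $w_i$ vanish on it by Lemma~\ref{lem:wind}.
\end{proof}

\begin{remark}
By Lemma~\ref{lem:chain}, the group $\Gamma_f$ always contains $\ZZ^{\nu_f}$. Thus every singularity attains the bound of Proposition~\ref{prop:bound}, and our task is to find one more generator.
\end{remark}

\section{Abelian subgroups and adjacency}\label{sect:adj}
\begin{definition}
Let $g=g_0(x_1,\dots,x_e)+x_{e+1}^2+\dots+x_n^2$, $e\ge2$, have an isolated critical point and be weighted homogeneous of degree $1$, with weights $q_1,\dots,q_e<\frac12$ and $q_i=\frac12$ for $i>e$. We call $g$ \emph{rigid} if $\Jac(g)$ vanishes in degree $1$. We denote by $b_g$ the dimension of the part of $\Jac(g)$ of degree less than $1$.
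\end{definition}

Let $g$ be rigid. Let $I_g\subset\cO$ be the ideal of germs of weighted order at least $1$, and $I_g^+$ the ideal of germs of weighted order greater than $1$. Fix $N_0$ with $\fm^{N_0}\subset I_g^+$ and assume that $N>N_0$. Jets are taken in $\cO/\fm^{N_0+1}$. Let $\cK_g$ be the Zariski closure of the set of jets of germs which are right equivalent to an element of $g+I_g^+$. It is an irreducible variety.

\begin{definition}
A germ $f$ is \emph{adjacent} to $g$ if its jet lies in $\cK_g$.
\end{definition}

Adjacency is preserved by coordinate changes, by limits, and by adding squares of new variables to $f$ and $g$. Since $g$ is rigid, its orbit under the weighted homogeneous coordinate changes is dense among the polynomials of degree $1$. Hence
\begin{equation}\label{eq:ideal}
\mbox{every element of $I_g$ is adjacent to $g$.}
\end{equation}
The differential at $g$ of the natural parametrization of $\cK_g$ has image $\fm J(g)+I_g$. Therefore
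\begin{equation}\label{eq:codim}
{\rm codim}\,\cK_g\le b_g+n.
\end{equation}

We first show that $\Gamma_g$ can be computed from deformations of lower weight. Let $Q$ be the space of polynomials of ordinary degree at most $2$ in $x_1,\dots,x_e$. All monomials in $Q$ have weighted degree less than $1$.

\begin{lemma}\label{lem:lef}
For a general three-dimensional linear subspace $U\subset Q$, the inclusion $(g+U)\cap X_g\subset X_g$ induces an isomorphism of fundamental groups.
\end{lemma}

\begin{proof}
We use the local Lefschetz theorem \cite{HL}, \cite[Part II, 1.3]{GM} in the following form. Let $D$ be a Whitney stratified hypersurface germ at the origin of a vector space. Let $U$ be a three-dimensional linear subspace which is transversal to all strata outside the origin. Then the local complements of $D$ in $U$ and in the whole space have the same fundamental group.

Let $D_3\subset D$ be the set of functions whose zero fiber has total Milnor number at least $3$. As the strata of $D\setminus D_3$ we take the loci where the singularities of the zero fiber are $A_1$, $2A_1$, or $A_2$. Every subscheme of $\CC^e$ of length at most $3$ imposes independent conditions on $Q$. Hence $g+Q$ is transversal to these strata.

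We claim that each component $R$ of $(g+Q)\cap D_3$ has codimension at least $3$ in $g+Q$. Let $F$ be a general point of $R$ and $\eta$ a tangent vector to $R$ at $F$. Suppose that the zero fiber of $F$ has a singular point $p$ of corank at least $2$. We may assume that $p$ varies holomorphically along $R$. Differentiating $F(p)=0$ and $dF(p)=0$, we find that $\eta(p)=0$ and that $d\eta(p)$ vanishes on the kernel of the Hessian. These are at least three independent conditions. Otherwise all singular points are of type $A$, and their types are constant along $R$ near $F$. Then $\eta$ vanishes on the singular scheme of the zero fiber, which has length at least $3$. This proves the claim.

So a general $U$ avoids $D_3$ outside the origin. By Bertini's theorem, it is transversal to the other strata.
\end{proof}

\begin{theorem}\label{thm:prop}
Let $f$ be adjacent to a rigid polynomial $g$. Suppose that $\Gamma_g$ contains a free abelian group $A$ of rank $a$ which acts faithfully on $V$. Then $\Gamma_f$ contains a free abelian group of rank at least $\nu_f+a-b_g$.
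\end{theorem}

\begin{proof}
{\em Step 1: A torus of functions with a singularity of the type of $g$.}
Let $W$ be the variety of pairs $(F,p)\in\cP\times\CC^n$ such that the jet of $F(p+x)$ lies in $\cK_g$. It is isomorphic to the product of $\cK_g$ with an affine space and contains $(f,0)$. By (\ref{eq:codim}) we have $\dim W\ge\dim\cP-b_g$. Since $p$ is a critical point of $F$, the projection $W\to\cP$ is finite near $(f,0)$.

A general jet in $\cK_g$ is taken into $g+I_g^+$ by some jet $\varphi$ of a coordinate change. Over the generic point of $\cK_g$, such a $\varphi$ is defined over a finite extension of the function field. We replace $\cK_g$ by its normalization in this extension. This gives a normal finite covering $\widetilde W\to W$ on which $\varphi$ is a rational map.

Let $Z$ be an irreducible component of the germ of $\widetilde W\times_{\cP}\widetilde B$ at a point over $(f,0)$. It has the same dimension as $W$. Outside a proper analytic subset of $Z$, we have a holomorphic family of polynomials $F_s$, points $p_s$, and polynomial local isomorphisms $\varphi_s:(\CC^n,0)\to(\CC^n,p_s)$ with
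\[
F_s\circ\varphi_s\in g+I_g^+ .
\]
The Milnor number of $F_s$ at $p_s$ is $\mu_g$.

For general $s$, the point $p_s$ is the only singular point of the zero fiber of $F_s$. To see this, take an affine linear function $\ell$ which vanishes at $p_s$ and at no other critical point. The functions $F_s+t\ell^{N_0+1}$ have the same jet at $p_s$, and for small $t\ne0$ their zero fibers are smooth elsewhere.

By Lemma~\ref{lem:chain} and Proposition~\ref{prop:torus}, we obtain a torus $T$ of dimension
\[
k\ge\dim Z-\dim M\ge\nu_f-b_g
\]
which consists of such general points $s$, together with radii $r_0<\dots<r_l$. For $s\in T$, exactly $\mu_g$ critical values of $F_s$ are zero and the others have modulus greater than $r_0$.

{\em Step 2: Inserting the loops of $A$.}
Let $Y$ be the $2$-skeleton of an $a$-dimensional torus. By Lemma~\ref{lem:lef}, there is a map $Y\to X_g$ of the form $y\mapsto g+\eta_y$, $\eta_y\in Q$, which identifies $\pi_1(Y)$ with $A$. For $\eps>0$ write $\eps\ast x=(\eps^{q_1}x_1,\dots,\eps^{q_n}x_n)$ and put
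\[
\eta_y^\eps(x):=\eps\,\eta_y(\eps^{-1}\ast x).
\]
These polynomials tend to zero with $\eps$. Let $F^\eps_{s,y}\in\cP$ be the sum of $F_s$ and the Taylor polynomial of order $N_0$ of $\eta_y^\eps\circ\varphi_s^{-1}$ at $p_s$. As $\eps\to0$, we have
\begin{equation}\label{eq:limits}
F^\eps_{s,y}\longrightarrow F_s,\qquad
\eps^{-1}F^\eps_{s,y}\bigl(\varphi_s(\eps\ast x)\bigr)\longrightarrow g(x)+\eta_y(x),
\end{equation}
uniformly in $(s,y)\in T\times Y$ and for $x$ in compact sets.

Fix a small $\eps$. Let $\Omega_g$ and $r_g$ be the Milnor ball and the radius chosen for $g$. By the second limit in (\ref{eq:limits}),
\[
K_{s,y}:=\varphi_s(\eps\ast\Omega_g)\cap\{|F^\eps_{s,y}|\le\eps r_g\}
\]
is a tube containing $\mu_g$ critical points. Moreover, the local system $V(K_{s,y})$ on $T\times Y$ is isomorphic to the pull-back of the local system $V$ on $X_g$ under $T\times Y\to Y\to X_g$. By the first limit, the other $\mu_f-\mu_g$ critical values are close to the non-zero critical values of $F_s$. Hence $(s,y)\mapsto F^\eps_{s,y}$ is a map $T\times Y\to X_f$.

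{\em Step 3: Injectivity.}
Let $(\gamma,\alpha)\in\pi_1(T)\times A$ have trivial image in $\Gamma_f$. Applying Lemma~\ref{lem:wind} to the radii $r_0,\dots,r_l$ and taking differences, we find that $w_i(\gamma)=0$ for all $i$. So $\gamma=0$. By Lemma~\ref{lem:inj}, the loop $\alpha$ acts trivially on $V(K_{s,y})$. So $\alpha=0$. Therefore $\Gamma_f$ contains $\ZZ^{k+a}$.
\end{proof}

\section{Five invertible polynomials}\label{sect:five}
The polynomials of Theorem~\ref{thm:five} are listed in Table~\ref{tab:five} with integral systems of weights $(w_x,w_y;d)$ or $(w_x,w_y,w_z;d)$. The first four are exceptional bimodal singularities and carry Arnold's names. We call the last one $V_{20}$ in this paper.

\begin{table}[h]
\begin{center}
\begin{tabular}{|c||c|c|c|c|}
\hline
Name & $g_0$ & Weights & $\mu_g$ & $b_g$\\
\hline\hline
$E_{18}$ & $x^3+y^{10}$ & $(10,3;30)$ & 18 & 16\\
$Z_{17}$ & $x^3y+y^8$ & $(7,3;24)$ & 17 & 15\\
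$Q_{16}$ & $x^3+yz^2+y^7$ & $(7,3,9;21)$ & 16 & 14\\
$U_{16}$ & $x^3+y^5+z^3$ & $(5,3,5;15)$ & 16 & 14\\
$V_{20}$ & $x^3y+y^3z+z^3$ & $(7,6,9;27)$ & 20 & 16\\
\hline
\end{tabular}
\end{center}
\caption{Five rigid polynomials}\label{tab:five}
\end{table}

The socle of $\Jac(g_0)$ has degree $d+4$ in the first four cases and $d+10$ in the last one. There is no monomial of degree $4$, respectively $10$. The monomials of smaller degree are $1,y$, respectively $1,x,y,z$. By the duality of the Jacobian algebra, the five polynomials are rigid and $b_g$ has the stated value.

\begin{lemma}\label{lem:decomp}
Each of the five polynomials has a deformation $G$ by terms of lower weight whose zero fiber contains at least two simple singularities with Milnor numbers adding up to $b_g$.
\end{lemma}

\begin{table}[h]
\begin{center}
\begin{tabular}{|c||c|c|}
\hline
Name & $G$ & Singularities\\
\hline\hline
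$E_{18}$ & $x^3+y^5(y-1)^5$ & $E_8+E_8$\\
$Z_{17}$ & $x^3y+y^3(y-1)^5$ & $E_7+E_8$\\
$Q_{16}$ & $x^3+yz^2+y^2(y-1)^5$ & $E_6+E_8$\\
$U_{16}$ & $x^3+h(y,z)$ & $E_6+E_8$\\
$V_{20}$ & $x^3y+z\bigl((z-2y)^2+y(y-1)^2\bigr)$ & $A_8+E_6+A_2$\\
\hline
\end{tabular}
\end{center}
\caption{Decompositions with total Milnor number $b_g$}\label{tab:decomp}
\end{table}

\begin{proof}
The deformations are given in Table~\ref{tab:decomp}. In the first three cases the singular points lie on the $y$-axis, at $y=0$ and $y=1$.

For $U_{16}$, let $h$ be a member of the miniversal unfolding of the $E_8$-singularity $y^5+z^3$ whose zero fiber has singularities $A_3+A_4$. It exists because $A_3+A_4$ is a subdiagram of $E_8$ (see \cite{Sl}). Adding $x^3$ turns $A_3$ into $E_6$ and $A_4$ into $E_8$.

For $V_{20}$, note that $(z-2y)^2+y(y-1)^2=z^2-4yz+y(y+1)^2$. Thus the curve $G(0,y,z)=0$ has a node at $(1,2)$ and a tacnode at $(-1,0)$. These give singularities $A_2$ and $E_6$ of $G$. At the origin the quadratic part of $G$ is $yz$. Solving $\partial_yG=\partial_zG=0$ gives $z=-x^3+\cdots$ and $y=-3x^6+\cdots$. The restriction of $G$ to this curve is $-x^9+\cdots$, so the origin is of type $A_8$.
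\end{proof}

\begin{proposition}\label{prop:excess}
For each of the five polynomials, $\Gamma_g$ contains a free abelian group of rank $b_g+1$ which acts faithfully on $V$.
\end{proposition}

\begin{proof}
We use the notation of Section~\ref{sect:tori} with $g$ in place of $f$. Scaling the lower terms of $G$ by the $\CC^\ast$-action gives a curve $t\mapsto g_t$ in $\cP$ which passes through $g$ at $t=0$. The singular points of its zero fibers tend to the origin as $t\to0$. Lift it to an irreducible curve germ $C$ in a component $Z_0$ of $\widetilde B$. Let $\Lambda$ be the set of indices $j$ such that $v_j$ vanishes on $C$.

As long as some $v_j$ with $j\in\Lambda$ does not vanish on $Z_{i-1}$, let $Z_i$ be a component of its zero set which contains $C$. We arrive at a germ $Z_k$ of codimension $k$ on which all $v_j$ with $j\in\Lambda$ vanish. Near a point $g_t$, $t\ne0$, the functions in the image of $Z_k$ retain the full Milnor number of each singular point of the zero fiber of $g_t$. The family $\cP$ is versal at these points simultaneously, and simple singularities have modality zero. So $k\ge b_g$ by Lemma~\ref{lem:decomp}.

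Since $g_t$ has more than one critical point, it does not lie in $M$. Hence some $v_j$ does not vanish on $Z_k$, and the chain can be extended by one more step. Now apply Corollary~\ref{cor:rank}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:five}]
By Theorem~\ref{thm:prop} and Proposition~\ref{prop:excess}, the group $\Gamma_f$ contains $\ZZ^{\nu_f+1}$. The second statement follows from Proposition~\ref{prop:bound}.
\end{proof}

\section{Surface singularities}\label{sect:surface}
We show that every surface singularity in $\CC^3$ with $p_g\ge2$ is adjacent to one of the five polynomials. For a system of weights $(w;d)$, let $I(w;d)$ be the ideal of germs of weighted order at least $d$. Weights are listed in the order $x,y,z$.

We use the standard description of non-simple singularities. A germ with an isolated critical point which is not simple has corank at least $2$. If it has two variables, then either its order is at least $4$, or its cubic part is the cube of a linear form $u$. In the latter case it has weighted order at least $6$ when $u$ has weight $2$ and the other linear coordinate has weight $1$. The blow-ups in the next proof are those of Laufer \cite{La} and Reid \cite{Re}.

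\begin{proposition}\label{prop:pg}
Let $f(x,y,z)$ define an isolated singularity $S$ with $p_g\ge2$. Then in suitable coordinates one of the following holds.
\begin{itemize}
\item[{\rm (i)}] We have $f=z^2+h(x,y)$ with $h\in I(w;d)$, where $(w;d)$ is one of
\[
(1,1;6),\quad (2,1;8),\quad (3,1;10),\quad (3,2;14),\quad (4,1;12).
\]
\item[{\rm (ii)}] We have $f\in I(w;d)$, where $(w;d)$ is one of
\begin{gather*}
(1,1,1;4),\quad(1,1,2;5),\quad(2,1,2;6),\quad(2,1,3;7),\\
(3,1,4;9),\quad(3,2,5;12),\quad(4,3,5;15).
\end{gather*}
\end{itemize}
\end{proposition}

\begin{proof}
Let $\omega$ generate the canonical module of $S$. Then $p_g$ is the colength of the ideal of functions $u$ such that $u\omega$ is holomorphic on a resolution. In each case below we construct a proper modification $S'\to S$ on which $u\omega$ is regular for all $u\in\fm$. Since $p_g\ge2$, the surface $S'$ must have a singular point $P$ which is not a rational double point.

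{\em Multiplicity two.} Write $f=z^2+h(x,y)$. If $h$ has order at least $6$, we are done.

Let $h$ have order $4$ or $5$. We blow up the $(x,y)$-plane and let $S'$ be the double covering given in the chart $x=y\xi$, $z=y^2\zeta$ by
\[
\zeta^2+\tilde h=0,\qquad \tilde h=y^{-4}h(y\xi,y).
\]
Here $\tilde h$ is reduced and $\omega=d\xi\wedge dy/(y\zeta)$. After a linear change of $x$ and $y$, the point $P$ is the origin of this chart. If $\tilde h\in I(a,b;e)$, then $h\in I(a+b,b;e+4b)$. There are three possibilities. If $\tilde h$ has order at least $4$, we obtain $(2,1;8)$. If the cubic part of $\tilde h$ is a multiple of $(\xi+ty)^3$, we replace $x$ by $x+ty^2$ and obtain $(3,1;10)$. If it is a multiple of $y^3$, we obtain $(3,2;14)$.

Let $h$ have order $3$. Since $h$ is not simple, we may assume that $h\in I(2,1;6)$ and that $h$ contains $x^3$. Let $S'$ be the blow-up with weights $(2,1,3)$. It is smooth at the single point of the exceptional curve outside the chart $x=y^2\xi$, $z=y^3\zeta$. In this chart it is given by $\zeta^2+\tilde h=0$ with $\tilde h=y^{-6}h(y^2\xi,y)$, and again $\omega=d\xi\wedge dy/(y\zeta)$. The restriction $\tilde h(\xi,0)$ is a polynomial of degree $3$. So after replacing $x$ by $x+ty^2+t'y^3$, the point $P$ is the origin and the cubic part of $\tilde h$ is a non-zero multiple of $\xi^3$. Then $\tilde h\in I(2,1;6)$ and $h\in I(4,1;12)$.

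{\em Multiplicity three.} Write $f=f_3+f_4+\cdots$ and let $S'$ be the blow-up of the origin. By adjunction, $\omega$ has a simple pole along the exceptional Cartier divisor $\{f_3=0\}$. If $S'$ is singular along a curve, then this curve is a multiple line $z=0$ of the cubic $f_3$ on which $f_4$ vanishes. Then $f\in I(1,1,2;5)$.

Otherwise $P$ is an isolated singular point. We may assume that it is the origin of the chart $x=y\xi$, $z=y\zeta$, in which $S'$ has the equation
\[
\tilde f(\xi,y,\zeta)=f_3(\xi,1,\zeta)+yf_4(\xi,1,\zeta)+\cdots .
\]
If $\tilde f\in I(a,b,c;e)$, then $f\in I(a+b,b,c+b;e+3b)$. If $\tilde f$ has order at least $3$, we obtain $(2,1,2;6)$. If not, its quadratic part has rank one.

Suppose first that the quadratic part is not a multiple of $y^2$. After a linear change of $x,z$ and a replacement of $z$ by $z+ty^2$, it is $\zeta^2$. We can write
\[
\tilde f=u\cdot(\zeta-\psi(\xi,y))^2+h(\xi,y),
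\]
where $u$ is a unit, $\psi$ has order at least $2$, and $h$ is not simple.
\begin{itemize}
\item If $h$ has order at least $4$, then $\tilde f\in I(1,1,2;4)$. We obtain $(2,1,3;7)$.
\item If the cubic part of $h$ is a multiple of $(\xi+ty)^3$, we replace $x$ by $x+ty^2$. We also replace $z$ by $z+t'y^3$ to remove the term $y^2$ from $\psi$. Then $\tilde f\in I(2,1,3;6)$, and we obtain $(3,1,4;9)$.
\item If the cubic part of $h$ is a multiple of $y^3$, then $h\in I(1,2;6)$, so $h(\xi,0)$ has order at least $6$. A double point of a reduced plane cubic is of type $A_1$, $A_2$, or $A_3$. Hence $z^2$ divides $f_3$, and $y$ divides $\psi$. Then $\tilde f\in I(1,2,3;6)$, and we obtain $(3,2,5;12)$.
\end{itemize}

Now suppose that the quadratic part is a multiple of $y^2$. Then $f_3$ is a form in $x$ and $z$ only. Write $\tilde f=u\cdot(y-\psi(\xi,\zeta))^2+h(\xi,\zeta)$ as before. Putting $y=0$ gives $h=f_3(\xi,\zeta)-u\psi^2$. So the cubic part of $h$ is $f_3$, and we may assume that $f_3=z^3$ and $h\in I(1,2;6)$. Then $\psi\in I(1,2;3)$ and $\tilde f\in I(1,3,2;6)$. We obtain $(4,3,5;15)$.

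{\em Multiplicity at least four.} This is the case $(1,1,1;4)$.
\end{proof}

Two of these twelve cases require the following lemma.

\begin{lemma}\label{lem:tangent}
Let $g$ be rigid and $(w;d)$ a system of weights. Let $\cP_{<d}$ be the span of the monomials of $w$-degree less than $d$. Suppose that there are a polynomial $F_0$ of $w$-degree at most $d$ and a local coordinate system such that, with $I_g$ formed in these coordinates,
\[
F_0\in I_g\qquad\mbox{and}\qquad \cO=\cP_{<d}+J(F_0)+I_g .
\]
Then every element of $I(w;d)$ is adjacent to $g$.
\end{lemma}

\begin{proof}
Write $F_0=H_0+l_0$ with $H_0$ of degree $d$ and $l_0\in\cP_{<d}$. Let $\varphi_0$ be the jet of the given coordinate change. For a polynomial $H$, consider the map
\[
(l,p,\varphi)\longmapsto (H+l)(p+\varphi(x))\in\cO/I_g,
\]
where $l\in\cP_{<d}$, $p\in\CC^n$, and $\varphi$ is a jet of a coordinate change. For $H=H_0$ this map vanishes at $(l_0,0,\varphi_0)$ and is a submersion there. So for each $H\in\cP$ near $H_0$ it has a zero near that point.

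Let $f\in I(w;d)\cap\cP$ be such that its part of degree $d$ is near $H_0$. We apply the above to $H=t^{-d}f(t^wx)$ for small $t\neq0$ and obtain bounded $l_t$ and $p_t$. By (\ref{eq:ideal}), the germ of $f(x)+t^dl_t(t^{-w}x)$ at the point $t^wp_t$ is adjacent to $g$. As $t\to0$, the jets of these germs tend to the jet of $f$. Hence $\cK_g$ contains an open subset of the linear space of jets of elements of $I(w;d)$. It therefore contains the whole space.
\end{proof}

\begin{proposition}\label{prop:adj}
Each germ in Proposition~\ref{prop:pg} is adjacent to one of the five polynomials.
\end{proposition}

\begin{proof}
Comparing monomials, we find the inclusions
\begin{align*}
I(4,1;12)&\subset I(10,3;30), & I(2,1;8),\ I(3,1;10)&\subset I(7,3;24),\\
I(2,1,2;6)&\subset I(5,3,5;15), & I(2,1,3;7),\ I(3,1,4;9)&\subset I(7,3,9;21),\\
I(4,3,5;15)&\subset I(7,6,9;27).
\end{align*}
By (\ref{eq:ideal}), this settles seven cases. We treat the other five in turn.

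{\em The case $(1,1,1;4)$.} Since $\cK_g$ is closed, we may assume that the quartic part of $f$ defines a smooth curve. Choose coordinates in which $(0:1:0)$ is a flex with tangent $z=0$. Then $y^4$, $xy^3$, $x^2y^2$ do not occur in $f$, and $f\in I(7,6,9;27)$. So $f$ is adjacent to $V_{20}$.

{\em The case $(3,2;14)$.} Here $h=ay^7+h'$ with $a\in\CC$ and $h'\in I(2,1;8)$. The germ $h$ is the limit of $at^{-3}y(x+ty^2)^3+h'$ as $t\to\infty$. In the coordinates $x+ty^2$, $y$, the ideal $I(2,1;8)$ is unchanged and these germs lie in $I(7,3;24)$. So $f$ is adjacent to $Z_{17}$.

{\em The case $(3,2,5;12)$.} Here $f=ay^6+f'$ with $f'\in I(2,1,3;7)$. In the same way, the germs $at^{-3}(x+ty^2)^3+f'$ show that $f$ is adjacent to $Q_{16}$.

In the last two cases we apply Lemma~\ref{lem:tangent} to $E_{18}$. We put $\xi=x-y^2$ and use $\xi,y$ as coordinates. In two variables we then have
\[
I_g=(\xi^3,\ \xi^2y^4,\ \xi y^7,\ y^{10}).
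\]

{\em The case $(1,1;6)$.} Take $F_0=\xi^3$. The quotient $\cO/(J(F_0)+I_g)$ is spanned by $y^k$ for $0\le k\le9$ and $\xi y^{k-2}$ for $2\le k\le8$. In it,
\[
x^iy^{k-2i}=y^k+i\,\xi y^{k-2}.
\]
The monomial on the left has degree at most $5$ if $k-5\le i\le k/2$. There is such an integer $i\ge0$ for every $k\le9$, and there are at least two for $2\le k\le8$. Hence the lemma applies.

{\em The case $(1,1,2;5)$.} Take
\begin{align*}
F_0&=z^2-2z(x^3+y^3)+x^3-3x^2y^2+3xy^4+2x^4y\\
&=(z-x^3-y^3)^2+\xi^3+2x^3y\,\xi-x^6 .
\end{align*}
The first line shows that $F_0$ has weighted degree at most $5$. The second shows that $F_0\in I_g$ in the coordinates $\xi$, $y$, $z-x^3-y^3$. Differentiating in these coordinates, we obtain the following relations modulo $J(F_0)+I_g$:
\[
z=x^3+y^3,\qquad \xi y^6=0,\qquad 3\xi^2+2y^7+12\,\xi y^5+18\,\xi^2y^3=0 .
\]
Multiplying the last one by $y^3$, $y^2$, and $y$ gives
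\[
\xi^2y^3=0,\qquad \xi^2y^2=-\tfrac23y^9,\qquad \xi^2y=-\tfrac23y^8 .
\]
So the quotient is spanned by $y^k$ for $k\le9$ and $\xi y^k$ for $k\le5$. The space $\cP_{<5}$ contains $y^k$ for $k\le4$ and $\xi y^k$ for $k\le2$. It also contains
\begin{align*}
\xi^2&=-\tfrac23y^7-4\xi y^5, & x^3y&=y^7+3\xi y^5,\\
xy^3&=y^5+\xi y^3, & x^2y&=y^5+2\xi y^3-\tfrac23y^8,\\
x^4&=y^8, & x^2y^2&=y^6+2\xi y^4-\tfrac23y^9,\\
x^3&=y^6+3\xi y^4-2y^9, & xyz&=y^6+\xi y^4+y^9 .
\end{align*}
The first five elements give $y^7$, $\xi y^5$, $y^8$, $y^5$, $\xi y^3$. The last three have determinant $\frac13$ with respect to $y^6$, $\xi y^4$, $y^9$. Hence the lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surface}]
Combine Propositions~\ref{prop:pg} and~\ref{prop:adj} with Theorem~\ref{thm:five}. A Gorenstein surface singularity with $p_g=1$ is minimally elliptic by \cite{La}.
\end{proof}

\section{Singularities in any number of variables}\label{sect:all}
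\begin{proposition}\label{prop:corank}
Every germ of corank at least $5$ is adjacent to $U_{16}$.
\end{proposition}

\begin{proof}
By the splitting lemma, we may assume that $f\in\fm^3$ and $n\ge5$. Denote the variables by $x,y,z,u,v,t_1,\dots,t_{n-5}$. We apply Lemma~\ref{lem:tangent} to the weights $(1,\dots,1;3)$ and the polynomial
\begin{align*}
F_0&=x^3+z^3+y^2v+yu^2+uxz+uv+\textstyle\sum t_i^2\\
&=x^3+y^5+z^3-xy^2z+u'v'+\textstyle\sum t_i^2,
\end{align*}
where $u'=u+y^2$ and $v'=v+y(u-y^2)+xz$. It lies in $I_g$ in the coordinates $x,y,z,u',v',t_i$. Modulo $J(F_0)$ we have
\[
t_i=0,\quad u=-y^2,\quad v=2y^3-xz,\quad 3x^2=y^2z,\quad 3z^2=xy^2 .
\]
So $\cO/(J(F_0)+I_g)$ is spanned by $y^k$ for $k\le4$, by $xy^k$ and $zy^k$ for $k\le3$, and by $xz$ and $xyz$. All of these except $xy^3$, $zy^3$, $xyz$ are, up to sign, monomials of degree at most $2$ in $x,y,z,u$. The remaining three are obtained from the relations $xv=2xy^3$, $zv=2zy^3$, and $yv=2y^4-xyz$, which hold in the quotient.
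\end{proof}

Let $H(f)\subset\cO$ be the ideal generated by the minors of size $n-1$ of the Hessian matrix of $f$, and put
\[
\kappa(f):=\dim\cO/(J(f)+H(f)).
\]

\begin{lemma}\label{lem:kappa}
If $M$ is smooth at $f$, then $\modal(f)\le\kappa(f)$.
\end{lemma}

\begin{proof}
Let $\overline J$ be the integral closure of $J=J(f)$. The derivative of a $\mu$-constant deformation of $f$ lies in $\overline J$ \cite[Theorem~1.1]{Gr}. Hence the tangent space of $M$ is contained in $\overline J$, and $\modal(f)\le\dim\overline J/J$.

In general linear coordinates, the polar curve $\Pi=\{\partial_2f=\dots=\partial_nf=0\}$ is reduced. For $h\in\overline J$, the function $h/\partial_1f$ is integral over $\cO_\Pi$. The maximal minors of the Jacobian matrix of $\Pi$ lie in the conductor of $\cO_\Pi$. So their products with $h$ lie in $J$. As the coordinates vary, these minors generate $H(f)$. Thus $H(f)$ annihilates $\overline J/J$. Since $\Jac(f)$ is Gorenstein, the annihilator of $H(f)$ in it has dimension $\kappa(f)$.
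\end{proof}

\begin{lemma}\label{lem:bounded}
The function $\kappa$ is bounded on the set of germs $f\in\fm^2$ in four variables which are not adjacent to $E_{18}$.
\end{lemma}

\begin{proof}
The condition $\kappa(f)\ge k$ is equivalent to
\[
\dim\cO/(J(f)+H(f)+\fm^k)\ge k.
\]
So it is a constructible condition on a finite jet of $f$, and so is non-adjacency. Suppose that the lemma is false. Since $\CC$ is uncountable, a decreasing sequence of non-empty sets of formal power series defined by such conditions has a non-empty intersection. We obtain a formal power series $f$ with $\kappa(f)=\infty$ whose jet is not in $\cK_g$, where $g$ is of type $E_{18}$.

There is a non-constant formal arc $\gamma(t)$ along which $J(f)+H(f)$ vanishes. Then $f$ vanishes along it as well. Let $\Bbbk$ be an algebraic closure of $\CC(\!(t)\!)$, and let $f_t$ be the power series over $\Bbbk$ obtained by expanding $f$ at $\gamma(t)$. It is singular along the smooth formal curve $s\mapsto\gamma(t+s)-\gamma(t)$, and its Hessian has rank at most $2$ there.

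Choose formal coordinates $x,y,z,u$ over $\Bbbk$ in which this curve is the $y$-axis. Then $f_t\in(x,z,u)^2$. Its part of degree $2$ in $x,z,u$ is a degenerate quadratic form over $\Bbbk[\![y]\!]$. After a $\Bbbk[\![y]\!]$-linear change of $x,z,u$, this form does not involve $x$. Hence
\[
f_t\in(z,u)^2+(x,z,u)^3\subset I_g .
\]
By (\ref{eq:ideal}), the jet of $f_t$ is a $\Bbbk$-point of $\cK_g$. In the original coordinates its coefficients lie in $\CC[\![t]\!]$. Putting $t=0$, we find that the jet of $f$ lies in $\cK_g$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Let $f$ be general and $X_f$ aspherical. By Theorem~\ref{thm:five} and Proposition~\ref{prop:corank}, the corank of $f$ is at most $4$. We may therefore replace $f$ by a stably equivalent germ in four variables. By Theorem~\ref{thm:five}, this germ is not adjacent to $E_{18}$. By Lemma~\ref{lem:kappa}, we can take for $m_0$ the bound of Lemma~\ref{lem:bounded}.
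\end{proof}

\section{Examples}\label{sect:ex}
Let $f(x,y,z)$ be a weighted homogeneous polynomial with an isolated critical point and reduced system of weights $(w_1,w_2,w_3;d)$. Put $R=\CC[x,y,z]/(f)$ and $a=d-w_1-w_2-w_3$. Then $p_g=\sum_{k\le a}\dim R_k$, and the curve ${\rm Proj}\,R$ has genus $\dim R_a$. The geometric genus is constant on the $\mu$-constant stratum. So Theorem~\ref{thm:surface} gives the following.

\begin{corollary}
If $a\ge\min(w_1,w_2,w_3)$, then no general member of the $\mu$-constant stratum of $f$ has an aspherical discriminant complement. This applies whenever ${\rm Proj}\,R$ has positive genus and $f$ is not simple elliptic.
\end{corollary}

For an invertible polynomial, ${\rm Proj}\,R$ underlies the orbifold curve ${\mathcal C}_{(f,G_0)}$ of \cite{ET}, where $G_0$ is generated by the exponential grading operator. By \cite{ET}, its genus is the number of junior elements with an isolated fixed point in the dual group $G_0^T$. Outside the simple elliptic cases, a single such symmetry of the mirror cusp singularity therefore rules out asphericity for the general members of the stratum of $f$. Examples are the polynomials
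\[
x^2+xy^3+yz^5,\qquad x^3y+y^3z+z^3x
\]
of \cite{ET}, whose curves have genus $2$ and $3$. By the proof of Proposition~\ref{prop:adj}, the first is adjacent to $E_{18}$ and the second to $V_{20}$. For $x^{p_1}+y^{p_2}+z^{p_3}$ with $p_1\le p_2\le p_3$, the condition of the corollary is $\frac1{p_1}+\frac1{p_2}+\frac2{p_3}\le1$.

As surface singularities, the five polynomials of Table~\ref{tab:five} have $p_g=1$. Hence the converse of Theorem~\ref{thm:surface} is false. For instance, the discriminant complement of
\[
x^3+y^{10}+z^2+\alpha xy^7+\beta xy^8
\]
with general $\alpha,\beta$ has the homotopy type of a complex of dimension $16$, while its fundamental group contains $\ZZ^{17}$.

The unimodal singularities are not adjacent to any of the five polynomials, in agreement with \cite{Al}. Our method also leaves open the case of the eight bimodal series, which appear in the extension of strange duality by Ebeling and Wall \cite{EW}.

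\end{document}
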